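\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\mathrm{M}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Com}{\mathrm{Com}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\ad}{ad}
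\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lct}{lct}

\title[Conjugacy classes of $\GL(n)$ over finite local rings]{On the number of conjugacy classes of $\GL(n)$ over finite quotients of $p$-adic rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cO$ be the valuation ring of a $p$-adic field, with maximal ideal $\cP$ of index $q$. We prove that the number of conjugacy classes of $\GL_n(\cO/\cP^\ell)$ is asymptotic to a constant multiple of $q^{n\ell}$ if and only if $n\le 10$. For these $n$, all jet schemes of the scheme of commuting pairs of $n\times n$ matrices have the expected dimension.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Overview}
Fix a finite extension $F$ of $\Q_p$. Write $\cO$ for its valuation ring, $\cP=\pi\cO$ for the maximal ideal, $q=|\cO/\cP|$ and $\cO_\ell=\cO/\cP^\ell$. Let $k_n(\ell)$ be the number of conjugacy classes of $\GL_n(\cO_\ell)$, which is also the number of its irreducible representations. Let $s_n(\ell)$ be the number of similarity classes in $\Mat_n(\cO_\ell)$.

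Classifying these classes for all $n$ is a wild problem \cite{Nag}, but one can still ask how fast their number grows when $n$ is fixed and $\ell\to\infty$. The companion matrices give $q^{n\ell}$ similarity classes, one for each monic polynomial of degree $n$. Over a finite field they account for the right order of magnitude. In this paper we determine the values of $n$ for which this remains true over the rings $\cO_\ell$.

\subsection{Similarity classes over finite local rings}\label{subsec:earlier}
The following results are the closest to ours. None of them is used in the proofs.
\begin{itemize}
\item[(AOPV)] For $n\le3$, Avni, Onn, Prasad and Vaserstein \cite{AOPV} classify the similarity classes and compute $k_n(\ell)$ and $s_n(\ell)$. Both have order of magnitude $q^{n\ell}$.
\item[(SS1)] Let $\Com_n$ be the scheme of pairs of commuting $n\times n$ matrices. For $n\le3$ all its jet schemes are irreducible; see Sethuraman and \v{S}ivic \cite{SS}.
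\item[(SS2)] For each $m\ge1$, the $m$th jet scheme of $\Com_n$ is reducible once $n$ is large enough \cite{SS}.
\end{itemize}
Jets of $\Com_n$ are the geometric counterpart of commuting pairs over $\cO_\ell$. Thus (SS2) indicates that the pattern of (AOPV) must break down, but it does not say where.

Rationality theorems for the generating series of class numbers are proved in \cite{dS,BDOP}, and the case $\ell=2$ is studied in \cite{PSS,Sin}. To our knowledge, the order of growth of $k_n(\ell)$ in $\ell$ had not been determined for any $n\ge4$.

\subsection{Description of results and organization of the paper}
Our main result is the following.

\begin{thm}\label{thm:main}
\leavevmode
\begin{itemize}
\item[(a)] If $n\le10$, then $q^{-n\ell}k_n(\ell)$ and $q^{-n\ell}s_n(\ell)$ have finite positive limits as $\ell\to\infty$.
\item[(b)] If $n\ge11$, then both tend to infinity. More precisely,
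\[
k_{11}(\ell)\gg \ell\, q^{11\ell},\qquad k_n(\ell)\gg q^{(1+\lfloor n^2/4\rfloor/3)\ell}\quad(n\ge12).
\]
\end{itemize}
\end{thm}

It follows that the log canonical threshold of $\Com_n$ equals its codimension for $n\le10$ and is smaller for $n\ge12$ (Corollary~\ref{cor:jets}). We do not determine whether the bounds in (b) are sharp.

The rescalings in our proofs resemble a device that Onn and Singla \cite{OS} used to decompose the unramified principal series of $\GL_3(F)$ over $\GL_3(\cO)$. They pass to `parabolic' subgroups defined by congruences below the diagonal, and rescale the matrix entries by powers of $\pi$. What remains is the action of a solvable group with a degenerate multiplication. Its stabilizers can be computed, and the result is carried back to $\GL_3(\cO)$.

Section~\ref{sec:integral} expresses the class numbers as integrals. In Section~\ref{sec:lower} a single rescaling produces matrices with large centralizers, and this gives (b). In Section~\ref{sec:boundary} we show that a failure of (a) would produce an invariant measure on the degenerate commutative subalgebras of $\Mat_n(F)$. Rescaling then reduces the vanishing of this measure to an inequality for stabilizers in a unipotent group. That inequality is proved for $n\le10$ in Section~\ref{sec:gradings}, and Section~\ref{sec:end} collects the conclusions.

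Several other ingredients have a history. The matrices of Section~\ref{sec:lower} are of the kind used by Nagornyi \cite{Nag} to prove wildness. Larsen and Lubotzky \cite{LL} observed that the growth of balls in the Bruhat--Tits building makes representation growth exceed the naive prediction in large rank, and (b) has the same cause. The boundary measure is built in the manner of Patterson \cite{Pat}. The limits of Cartan subalgebras which carry it form the variety of reductions of Iliev and Manivel \cite{IM}.

\subsection{Notation, conventions and tools}
Put $G=\GL_n(F)$, $K=\GL_n(\cO)$, $\fg=\Mat_n(F)$ and $\Lambda=\Mat_n(\cO)$. We normalize $|\pi|=q^{-1}$ and $\vol(\Lambda)=1$. The group $G$ acts on $\fg$ and $\bigwedge^n\fg$ by conjugation, and $\|\cdot\|$ denotes the maximum norm in the standard bases, which is $K$-invariant. Implied constants may depend on $n$ and $F$.

For a non-zero decomposable vector $v=a_1\wedge\dots\wedge a_n\in\bigwedge^n\fg$, let $A_v$ be the span of the $a_i$. Let $d_vx$ be the Haar measure on $A_v$ for which $\sum\cO a_i$ has volume one. Conjugation by $g$ carries $d_vx$ to $d_{gv}x$, and
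\begin{equation}\label{eq:unitball}
\int_{A_v\cap\Lambda}d_vx=\|v\|^{-1}.
\end{equation}

A Cartan subalgebra $\ft\subset\fg$ is an \'etale subalgebra of dimension $n$. We write $T=\ft^\times$, $\cO_\ft$ for its maximal order, and $v_\ft$ for the wedge of a basis of $\cO_\ft$. There are finitely many $\ft$ up to conjugacy. If $D$ denotes the discriminant of the characteristic polynomial, the Weyl integration formula reads
\begin{equation}\label{eq:weyl}
\int_\fg f(x)\,dx=\sum_\ft\int_{G/T}\int_\ft f(gyg^{-1})\,|D(y)|\,d_{v_\ft}y\,dg\qquad(f\ge0),
\end{equation}
for suitable invariant measures $dg$.

\section{An integral}\label{sec:integral}

For $x\in\Lambda$ let $C_\ell(x)$ be the centralizer of $x$ in $\Mat_n(\cO_\ell)$. Put
\[
\tau_\ell(x)=q^{-n\ell}|C_\ell(x)|,\qquad \theta_\ell(x)=\frac{|C_\ell(x)^\times|}{\vol(K)\,|C_\ell(x)|}.
\]
Burnside's lemma gives
\begin{equation}\label{eq:burnside}
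q^{-n\ell}k_n(\ell)=\int_K\theta_\ell\,\tau_\ell\,dx,\qquad q^{-n\ell}s_n(\ell)=\int_\Lambda\theta_\ell\,\tau_\ell\,dx.
\end{equation}
The number $\theta_\ell(x)$ depends only on the image of $C_\ell(x)$ in $\Mat_n(\cO_1)$, and these images form a decreasing chain of subalgebras. Hence $\theta_\ell(x)$ lies in a fixed finite set of positive numbers, and for each $x$ it is eventually constant.

\begin{prop}\label{prop:integral}
If $D(x)\ne0$, then $\tau_\ell(x)$ is non-decreasing in $\ell$ and has a finite limit $\tau(x)\ge1$. There are constants $c_\ft>0$ such that
\[
\int_\Lambda\tau\,dx=\sum_\ft c_\ft\int_{G/T}\|gv_\ft\|^{-3}\,dg.
\]
\end{prop}

\begin{proof}
The operator $\ad x$ on $\Lambda$ has a kernel of rank $n$. If its non-zero elementary divisors are $\pi^{j_i}$, then $\tau_\ell(x)=\prod_i q^{\min(j_i,\ell)}$. This proves the first claim. It also shows that $\tau(x)=[\Lambda\cap A^\perp:[x,\Lambda]]$, where $A=F[x]$ and $\perp$ refers to the trace form.

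Let $R=A\cap\Lambda$, and let $R^\vee\subset A$ be the dual lattice. Since $\Lambda$ is self-dual, its projection to $A$ is $R^\vee$. Its projection $\Lambda_1$ to $A^\perp$ therefore satisfies
\[
\Lambda_1/(\Lambda\cap A^\perp)\simeq\Lambda/(R\oplus(\Lambda\cap A^\perp))\simeq R^\vee/R.
\]
Now $[x,\Lambda]=[x,\Lambda_1]$, and $\ad x$ has determinant $\pm D(x)$ on $A^\perp$. Hence
\[
\tau(x)=|D(x)|^{-1}[R^\vee:R]^{-1}.
\]
If $A=g\ft g^{-1}$, then \eqref{eq:unitball} gives
\begin{equation}\label{eq:index}
\|gv_\ft\|=[\cO_\ft:\ft\cap g^{-1}\Lambda g].
\end{equation}
So $[R^\vee:R]=[\cO_\ft^\vee:\cO_\ft]\,\|gv_\ft\|^2$. Substituting in \eqref{eq:weyl} and applying \eqref{eq:unitball} to the inner integral gives the formula.
\end{proof}

\section{A lower bound}\label{sec:lower}

\begin{prop}\label{prop:lower}
For $n\ge2$ we have
\[
\int_K\tau_\ell\,dx\gg\sum_{1\le m\le\ell/3}q^{m(\lfloor n^2/4\rfloor-3n+3)}.
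\]
\end{prop}

We first set up the rescaling. Let $a=\lfloor n/2\rfloor$, $b=n-a$ and $g=\mathrm{diag}(1_a,\pi^m1_b)$, with $m\ge1$. Put $\Lambda'=g\Lambda g^{-1}$ and $P=K\cap gKg^{-1}$. In block form,
\[
\pi^m\Lambda'=\begin{bmatrix}\cP^m&\cO\\ \cP^{2m}&\cP^m\end{bmatrix},\qquad
P=\begin{bmatrix}\cO&\cO\\ \cP^{m}&\cO\end{bmatrix}\cap K.
\]
In the coordinates $X\mapsto\pi^mgXg^{-1}$, the multiplication of $\pi^m\Lambda'$ is matrix multiplication twisted by $\pi^m$. So this ring is commutative modulo $\pi^{2m}\Lambda'$.

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Let $\Omega\subset\Lambda$ be the set of matrices whose characteristic polynomial is irreducible modulo $\cP$, and put $Y_m=\cO^\times+\pi^mg\Omega g^{-1}\subset K$. Scalars that differ modulo $\cP^m$ give disjoint pieces of $Y_m$, so $\vol(Y_m)\gg q^{-m(n^2-1)}$.

For $x\in Y_m$ the algebra $F[x]$ is an unramified field, and the lattices in $F^n$ stable under its valuation ring are the multiples of $g\cO^n$. Therefore, if $k\in K$ and $kY_mk^{-1}$ meets $Y_m$, then $k\in P$. As $[K:P]\ge q^{mab}$, the union $X_m$ of the $K$-conjugates of $Y_m$ satisfies
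\[
\vol(X_m)\gg q^{m(ab-n^2+1)}.
\]
The sets $X_m$ are disjoint, because $|D|=q^{-mn(n-1)}$ on $X_m$.

The lattice $H=\cO+\pi^m\Lambda'$ contains $\pi^{3m}\Lambda$ and has index $q^{m(n^2-1)}$ in $\Lambda$. For $x\in Y_m$, the map $\ad x$ sends $H$ into the traceless part of $\pi^{2m}\Lambda'$. This part has $q^{m(n^2-1)}$ residues modulo $\pi^{3m}\Lambda$. Hence
\[
|C_{3m}(x)|\ge q^{3mn^2-2m(n^2-1)}=q^{m(n^2+2)}.
\]
For $\ell\ge3m$ it follows that $\tau_\ell\ge\tau_{3m}\ge q^{m(n^2-3n+2)}$ on $X_m$. Multiply by $\vol(X_m)$ and sum over $m$.
\end{proof}

\section{A boundary measure}\label{sec:boundary}

We now turn to the convergence of the integrals in Proposition~\ref{prop:integral}.

\begin{defn}
A subspace $A\subset\fg$ is \emph{balanced} if it is a commutative unital subalgebra of dimension $n$, and every $a\in A$ has the same trace on $A$ as on $F^n$. Let $\cB$ be the set of non-zero decomposable $v\in\bigwedge^n\fg$ for which $A_v$ is balanced.
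\end{defn}

Cartan subalgebras are balanced, and $\cB\cup\{0\}$ is closed.

\begin{prop}\label{prop:patterson}
Suppose that $\int_{G/T}\|gv_\ft\|^{-3}dg=\infty$ for some $\ft$. Then there is a non-zero $G$-invariant measure $\mu$ on $\cB$, finite on bounded sets and concentrated on $\{v\mid\rad A_v\ne0\}$, such that
\begin{equation}\label{eq:frostman}
\mu\{v\mid\|v\|\le q^{-k}\}\le q^{-3k}\qquad(k\ge0).
\end{equation}
\end{prop}

\begin{proof}
Let $\nu$ be the image of $dg$ under $g\mapsto gv_\ft$, and put $b_j=\nu\{\|v\|\le q^j\}$. By \eqref{eq:index} we have $b_j=0$ for $j<0$, and $\|gv_\ft\|\le q^j$ implies $\pi^jg\cO_\ft g^{-1}\subset\Lambda$. Applying \eqref{eq:weyl} to the indicator function of $\Lambda$ gives $b_j\ll q^{jn^2}$. Together with the hypothesis, this shows that
\[
\gamma=\limsup_{j\to\infty} j^{-1}\log_qb_j\in[3,n^2].
\]

Given $\varepsilon>0$, take a large $j_0$ with $b_{j_0}\ge q^{(\gamma-\varepsilon/2)j_0}$. The quantity $b_jq^{-\gamma j-\varepsilon|j-j_0|}$ tends to zero as $j\to\infty$, so it has a maximum. At a maximizing $j$,
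\begin{equation}\label{eq:peak}
b_{j+k}\le q^{\gamma k+\varepsilon|k|}\,b_j\qquad(k\in\Z).
\end{equation}
The maximum is at least $q^{-\varepsilon j_0/2}$, whereas for bounded $j$ the quantity is $O(q^{-\varepsilon j_0})$. So the maximizing $j$ tends to infinity with $j_0$. We obtain sequences $j_i\to\infty$ and $\varepsilon_i\to0$ satisfying \eqref{eq:peak}.

Let $\mu_i$ be the image of $b_{j_i}^{-1}\nu$ under multiplication by $\pi^{j_i}$. By \eqref{eq:peak}, a subsequence converges on all compact open subsets of $\bigwedge^n\fg$ to a $G$-invariant measure $\mu$. The unit ball has $\mu$-measure one, and the ball of radius $q^k$ has measure at most $q^{\gamma k}$ for all $k\in\Z$. This gives \eqref{eq:frostman} and $\mu\{0\}=0$, so $\mu$ lives on $\cB$.

Finally, consider the invariant quadratic form $Q$ on $\bigwedge^n\fg$ with $Q(a_1\wedge\dots\wedge a_n)=\det(\tr a_ia_j)$. It equals $\pi^{2j_i}Q(v_\ft)$ on the support of $\mu_i$, so it vanishes on the support of $\mu$. In characteristic zero the trace form is non-degenerate on every reduced commutative subalgebra of $\fg$. Hence $\rad A_v\neq0$ for $v\ne0$ in the support of $\mu$.
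\end{proof}

To rule out such a measure we use gradings. A $\Z$-grading of a vector space $V$ induces a grading $\End(V)=\bigoplus\fg_j$. For a subspace $A\subset\End(V)$, let $\gr A=\bigoplus\gr_jA$ be the span of the lowest-degree components of its elements. It has the same dimension as $A$. If $A$ is a commutative algebra, then so is $\gr A$.

\begin{defn}\label{def:contracting}
Let $A\subset\End(V)$ be a commutative algebra and let $e\in\rad A$. A grading of $V$ is \emph{adapted} to $(A,e)$ if $A\subset\fg_{\ge0}$ and $e\in\fg_{\ge2}$. In that case let $\bar e$ be the component of $e$ of degree $2$, and put
\begin{gather*}
\fn_j=\{z\in\fg_j\mid[z,\bar e]=0,\ [z,\gr A]\subset\gr A\},\\
N=\sum_{j>0}j\dim\fn_j,\qquad W=\sum_{j}j\dim\gr_jA,\qquad r=\dim\rad A.
\end{gather*}
An adapted grading is \emph{contracting} if $N<2W+2r$.
\end{defn}

Write $x_{\mathrm{nil}}$ for the nilpotent part of $x$. On a commutative unital subalgebra $A\subset\fg$, the map $x\mapsto x_{\mathrm{nil}}$ is a linear projection onto $\rad A$. Given a $G$-invariant measure $\mu$ on $\cB$, let $\tilde\mu=d_vx\,d\mu(v)$. This is a $G$-invariant measure on the pairs $(v,x)$ with $x\in A_v$.

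\begin{thm}\label{thm:null}
Let $\mu$ be a $G$-invariant measure on $\cB$ which is finite on bounded sets and satisfies \eqref{eq:frostman}. Then the pairs $(v,x)$ for which $(A_v,x_{\mathrm{nil}})$ admits a contracting grading form a $\tilde\mu$-null set.
\end{thm}

\begin{proof}
Every grading of $F^n$ is $G$-conjugate to one in which the standard basis vectors are homogeneous, say of degrees $d_1,\dots,d_n$. Fix such a grading. The element $g=\mathrm{diag}(\pi^{d_i})$ acts by $\pi^j$ on the components of degree $j$ of $\fg$ and of $\bigwedge^n\fg$.

Suppose the grading is adapted to $(A_v,e)$, where $e=x_{\mathrm{nil}}$. The lowest component of $v$ is then $v_W$, of degree $W$, and it is the wedge of a basis of $\gr A_v$. Hence, for $j>0$, the space $\fn_j$ is the kernel of the linear map
\[
\phi_j(z)=(z\cdot v_W,\,[z,\bar e]),\qquad z\in\fg_j.
\]
Let $\rho_j$ be the rank of $\phi_j$.

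Fix values of $W$, $r$ and the $\rho_j$ for which $N<2W+2r$, and fix a positive integer $M$. Let $S$ be the set of pairs to which the grading is adapted with these values, and which satisfy the following conditions:
\begin{itemize}
\item $\|v\|,\|x\|,\|e\|\le M$ and $\|v_W\|\ge M^{-1}$;
\item each $\phi_j$ has a $\rho_j\times\rho_j$ minor of absolute value at least $M^{-1}$.
\end{itemize}
This is a Borel set, and the sets formed from it below are analytic, hence measurable. Let $K^1=1+\pi\Lambda$. The set in the theorem is covered by countably many translates of sets $K^1S$, so it suffices to show that $\tilde\mu(K^1S)=0$. Implied constants may now depend on $S$, but not on the integer $t\ge1$.

\smallskip
\noindent\emph{Step 1: passing to a parabolic subgroup.}
The group $P_t=K^1\cap g^{-t}K^1g^t$ has index $q^{t\sum_{j>0}j\dim\fg_j}$ in $K^1$. Let $Y_t=K^1g^tS$. Let $Z_t$ be the set of all pairs whose homogeneous components satisfy
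\[
\|v_{W+j}\|\le Mq^{-t(W+\max(j,0))},\qquad\|e_{2+j}\|\le Mq^{-t(2+\max(j,0))}\qquad(j\in\Z).
\]
The inequalities with $j\ge0$ hold on $g^tK^1S$, and those with $j\le0$ hold on $Y_t$. So $g^tP_tS\subset Y_t\cap Z_t$, and by invariance
\begin{equation}\label{eq:step1}
\tilde\mu(K^1S)\le q^{t\sum_{j>0}j\dim\fg_j}\,\tilde\mu(Y_t\cap Z_t).
\end{equation}

\smallskip
\noindent\emph{Step 2: the unipotent stabilizer.}
We have $K^1=BU$, where $B=1+\pi(\Lambda\cap\fg_{\le0})$ and $U=1+\pi(\Lambda\cap\fg_{>0})$, and Haar measure on $K^1$ is the product measure. The group $B$ preserves norms and does not raise degrees, so it preserves $Z_t$.

Let $(v,x)\in S$ and $u=1+z_1+z_2+\dots\in U$, with $z_j\in\fg_j$. Take the component of degree $W+j$ of $\pi^{-tW}ug^tv$ and the component of degree $2+j$ of $\pi^{-2t}(ug^t)\cdot e$. Together they equal $\phi_j(z_j)$ plus terms that involve $u$ only through $z_1,\dots,z_{j-1}$.

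Once $z_1,\dots,z_{j-1}$ are fixed, the condition $ug^t(v,x)\in Z_t$ therefore confines $\phi_j(z_j)$ to a ball of radius $Mq^{-tj}$. This confines $z_j$ to a set of measure $\ll q^{-tj\rho_j}$. It follows that for every $y\in Y_t$, the set $\{k\in K^1\mid ky\in Z_t\}$ has measure $\ll q^{-t\sum j\rho_j}$. Integrating over the $K^1$-invariant set $Y_t$ gives
\begin{equation}\label{eq:step2}
\tilde\mu(Y_t\cap Z_t)\ll q^{-t\sum_{j>0}j\rho_j}\,\tilde\mu(Y_t).
\end{equation}

\smallskip
\noindent\emph{Step 3: the size of $Y_t$.}
On $Y_t$ we have
\[
\|v\|\asymp q^{-tW},\qquad\|x\|\le M,\qquad\|x_{\mathrm{nil}}\|\le Mq^{-2t},\qquad\dim\rad A_v=r.
\]
So the fiber of $Y_t$ over $v$ lies in the ball of radius $M$, and it meets each coset of $\rad A_v$ inside a ball of radius $Mq^{-2t}$. By \eqref{eq:unitball} this fiber has measure $\ll q^{tW-2tr}$. By \eqref{eq:frostman} the possible $v$ have measure $\ll q^{-3tW}$. Hence $\tilde\mu(Y_t)\ll q^{-t(2W+2r)}$.

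Combining this with \eqref{eq:step1} and \eqref{eq:step2} gives $\tilde\mu(K^1S)\ll q^{t(N-2W-2r)}$, which tends to zero as $t\to\infty$.
\end{proof}

\section{Contracting gradings}\label{sec:gradings}

This section consists of linear algebra, and it is where the hypothesis $n\le10$ enters.

\begin{thm}\label{thm:gradings}
Let $n\le10$ and let $A\subset\fg$ be balanced, with $\rad A\ne0$. Then $(A,e)$ admits a contracting grading for every $e$ in a non-empty Zariski open subset of $\rad A$.
\end{thm}

\subsection{Reduction to local algebras}
Write $A=\prod_i(L_i\oplus\fm_i)$, where the $L_i$ are fields and the $\fm_i$ are nilpotent ideals. Let $F^n=\bigoplus V^{(i)}$ be the corresponding decomposition. The trace condition, applied to the idempotents, shows that $L_i\oplus\fm_i$ and $V^{(i)}$ have the same dimension.

We grade each $V^{(i)}$ by $L_i$-subspaces, trivially if $\fm_i=0$. An element normalizing $\gr A$ acts on it as a derivation, and so commutes with the \'etale subalgebra $\prod L_i$. Hence each of $N$, $W$ and $r$ is the sum of the corresponding numbers for the factors, computed over $L_i$ and multiplied by $[L_i:F]$.

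We may therefore work over a field $L$ of characteristic zero, with
\[
A=L\oplus\fm\subset\End(V),\qquad\dim V=n\in[2,10],\qquad r=\dim\fm=n-1.
\]
Let $e$ belong to the open subset of $\fm$ on which all powers have maximal rank. Let $\lambda=(\lambda_i)$ be the Jordan type of $e$, let $h\ge2$ be its largest part, and let $m_s$ be the number of parts equal to $s$. Then $a^h=0$ for all $a\in\fm$, so $\fm^h=0$ by polarization. For each grading we write $\fb=\gr\fm$.

\subsection{The radical grading}

\begin{lem}\label{lem:radical}
If $h=2$, or if $h=3$ and $m_3=1$, then $(A,e)$ admits a contracting grading.
\end{lem}

\begin{proof}
Choose complements $V_i$ to $\fm^{i+1}V$ in $\fm^iV$. Place $V_i$ in degree $2i$ and put $v_i=\dim V_i$. This grading is adapted. If $h=2$, then $W=2r$ and $N\le2v_0v_1$. The grading is contracting because $\lfloor n^2/4\rfloor<3(n-1)$ for $2\le n\le10$.

Let $h=3$ and $m_3=1$. The matrix $a^2$, whose entries are quadratic forms in $a\in\fm$, has rank one. By unique factorization, $a^2=\xi(a)\eta(a)$ for a column $\xi$ and a row $\eta$ of homogeneous polynomials. The statement is invariant under transposition, so we may assume that one of the following holds:
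\begin{itemize}
\item[(i)] $\xi$ and $\eta$ are linear maps, both of rank at least $2$;
\item[(ii)] $v_2=1$.
\end{itemize}
In both cases $e\fm V=V_2$. In (i) this follows from $2ea=\xi(e)\eta(a)+\xi(a)\eta(e)$.

Write the elements of $\fg_2$ as pairs $(\alpha\colon V_0\to V_1,\ \beta\colon V_1\to V_2)$, so that
\[
[(\alpha,\beta),(\alpha',\beta')]=\beta\alpha'-\beta'\alpha.
\]
If $\bar e=(\alpha_0,\beta_0)$, then $\beta_0$ is onto, and hence so is $\ad\bar e\colon\fg_2\to\fg_4$. Therefore
\begin{equation}\label{eq:radical}
N/2\le\sigma:=v_0v_1+v_1v_2+v_0v_2,
\end{equation}
with equality only if the whole centralizer of $\bar e$ in $\fg_2$ normalizes $\fb$. With $d=\dim\fb_4\ge\dim\fm^2$ we have $W=2r+2d$. So we must show that $N/2<3r+2d$.

In case (i), $\dim\fm^2$ is the dimension of the span of the products $\xi_i\eta_j$. Comparing leading monomials shows that this is at least $\operatorname{rk}\xi+\operatorname{rk}\eta-1\ge v_2+1$. So $d\ge v_2+1\ge3$. On the other hand $\sigma\le\lfloor n^2/3\rfloor\le3r+6$, and $\sigma=3r+6$ forces $n=10$ and $v_2\ge3$. Hence $\sigma<3r+2d$.

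In case (ii), $\sigma=r+v_0v_1$ with $v_0+v_1=r$. So $\sigma<3r+2d$ unless $n=10$, $d=1$ and $\{v_0,v_1\}=\{4,5\}$, and then $\sigma=3r+2d$. Suppose that in this situation equality holds in \eqref{eq:radical}. The line $\fb_4$ is spanned by $e^2$, which vanishes on a hyperplane $V_0'\ne0$ of $V_0$.

Bracketing $(\alpha,\beta)\in\fb_2$ with all $(\alpha',0)$ such that $\beta_0\alpha'=0$ shows that $\beta\in L\beta_0$. Hence the $8$-dimensional space $\fb_2$ contains a $7$-dimensional space of pairs $(\alpha,0)$. Every $\beta'$ occurs in a pair commuting with $\bar e$, so each such $\alpha$ vanishes on $V_0'$. But these $\alpha$ form a space of dimension at most $v_1\le5$, a contradiction.
\end{proof}

\subsection{The Dynkin grading}
From now on, either $h\ge4$, or $h=3$ and $m_3\ge2$. Decompose $V$ into Jordan blocks $J_i=L[e]/(e^{\lambda_i})$. Give the basis $1,e,e^2,\dots$ of $J_i$ the degrees $1-\lambda_i,3-\lambda_i,\dots,\lambda_i-1$. The centralizer of $e$ has a basis of maps $E^w_{ij}\colon J_j\to J_i$ of degree $w$, where
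\[
w=|\lambda_i-\lambda_j|,\ |\lambda_i-\lambda_j|+2,\ \dots,\ \lambda_i+\lambda_j-2.
\]
Here $E^w_{ij}$ sends $1$ to a power of $e$. We have $E^w_{ij}E^{w'}_{jk}=E^{w+w'}_{ik}$, read as zero when $w+w'>\lambda_i+\lambda_k-2$. Let $\fu$ be the span of the $E^w_{ij}$ with $w>0$.

An open subset of $\fm$ lies in the conjugacy class of $e$. So $\fm$ lies in the tangent space $[\End(V),e]$, which is the orthogonal complement of the centralizer of $e$. The trace form is non-degenerate on the degree zero part of that centralizer. Hence $\fm\subset\fu$, and the grading is adapted.

Thus $\fb$ is a graded commutative subalgebra of $\fu$, of dimension $n-1$, containing $e$. It is a module over $L[e]/(e^{h-1})$ in which $\langle e,\dots,e^{h-1}\rangle$ is free. This submodule therefore has a graded complement, of dimension $n-h$. Write the complement as a direct sum of cyclic graded modules, which we call \emph{strings}. Let $\Sigma$ be the sum of $\deg(b)-2$ over a homogeneous basis of the complement. Put
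\[
\Gamma_j=\dim\fu_j/\fn_j,\qquad\Gamma=\sum_j j\,\Gamma_j,\qquad o=n^2-\sum_{i,j}\min(\lambda_i,\lambda_j).
\]
We have $\sum_j j\dim\fu_j=o$. Hence $N=o-\Gamma$ and $W=2(n-1)+(h-1)(h-2)+\Sigma$. The grading is therefore contracting if and only if
\begin{equation}\label{eq:goal}
\Gamma+2\Sigma>2\Delta,\qquad\text{where }\Delta=\tfrac12o-3(n-1)-(h-1)(h-2).
\end{equation}
Note that $\Gamma\ge0$, with equality only if $[\fu,\fb]\subset\fb$.

We prove \eqref{eq:goal} for every graded commutative subalgebra $\fb\subset\fu$ of dimension $n-1$ that contains $e$. Consider the torus which scales the blocks $J_i$, and replace $\fb$ by its limit under a generic one-parameter subgroup. This preserves $\Sigma$ and cannot increase $\Gamma$. So we may assume that $\fb$, and hence each $\fn_j$, is spanned by block diagonal elements and by some of the $E^w_{ij}$ with $i\ne j$.

A string of dimension $k$ starting in degree $w$ contributes $k(w+k-3)$ to $\Sigma$. This is at least $k$ unless the degrees of the string are $\{1\}$, $\{2\}$ or $\{1,3\}$. Let $c_1,c_2,c_3$ be the numbers of strings of these three kinds. Then
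\begin{equation}\label{eq:strings}
\Sigma\ge-c_1,\qquad\Sigma\ge n-h-2c_1-c_2-2c_3.
\end{equation}
The first kind comes from maps between blocks of sizes $1$ and $2$. The second comes from sizes $2$ and $2$, or $1$ and $3$. The third comes from sizes $2$ and $3$. For each of the three pairs of unequal sizes, the lowest-degree maps in opposite directions do not commute. Therefore
\[
c_1\le m_1m_2,\qquad c_2\le m_2^2+m_1m_3,\qquad c_3\le m_2m_3.
\]

By the first inequality in \eqref{eq:strings}, condition \eqref{eq:goal} holds whenever $\Delta+m_1m_2<0$. Computing $\Delta$ for the partitions under consideration leaves sixteen of them. For the following nine, $m_2m_3=0$ and the second inequality gives $\Sigma>\Delta$.
\[
\begin{array}{c|ccccccccc}
\lambda&3^3&4^21&5^2&541&4^22&4^21^2&43^2&431^3&421^4\\ \hline
\Delta&1&0&1&0&4&3&3&0&-4\\
\Sigma\ge&6&5&5&5&5&6&6&3&-3
\end{array}
\]
The other seven are
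\[
\begin{array}{c|ccccccc}
\lambda&3^221&3^31&3^22^2&3^221^2&42^3&42^21^2&4321\\ \hline
\Delta&0&4&3&2&0&-1&2
\end{array}
\]
and they are treated in the next three lemmas. Let $\mathfrak y\simeq\Mat_{m_2}(L)$ be the span of the $E^2_{ij}$ with $\lambda_i=\lambda_j=2$, and put $b=\dim\fb\cap\mathfrak y$.

\begin{lem}\label{lem:three}
Inequality \eqref{eq:goal} holds for $\lambda=3^221,\ 3^31,\ 3^22^2,\ 3^221^2$.
\end{lem}

\begin{proof}
Identify $\fu_4$ with $\Mat_{m_3}(L)$, so that $e^2$ is the identity matrix, and put $s=\dim\fb_4$. For $w=1,2,3$ let $\fv_w$ be the span of the $E^w_{ij}$ for which exactly one of $\lambda_i,\lambda_j$ equals $3$, and put $d_w=\dim\fb\cap\fv_w$. Multiplication by $e$ shows that $d_1\le d_3$ and $\dim\fb_2\le b+d_2+s$. Thus
\begin{equation}\label{eq:three}
\begin{gathered}
\Sigma=d_3-d_1+2(s-1)-c_1,\\
d_1+d_2+d_3+2(s-1)\ge n-3-b-c_1.
\end{gathered}
\end{equation}
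We also have $[\mathfrak y,\fv_1]=\fv_3$, and commutativity forces $d_1=0$ if $\mathfrak y\subset\fb$.

Suppose first that some invertible $f\in\Mat_{m_3}(L)$ is orthogonal to $\fb_4$. Then $\tr(f[z,a])$ is a perfect pairing between $\fv_{4-w}$ and $\fv_w$, and it vanishes when $z\in\fn_{4-w}$ and $a\in\fb$. So $\Gamma_{4-w}\ge d_w$, and \eqref{eq:three} gives
\[
\Gamma+2\Sigma\ge2(n-3-b-2c_1)+(d_3-d_1).
\]
For the four partitions, in the order listed, the right side is at least $6,14,6,4$, while $2\Delta=0,8,6,4$. In the last two cases, equality with $2\Delta$ would require $\mathfrak y\subset\fb$ and $\Gamma_1=d_3=d_1=0$. This is impossible, since $[\mathfrak y,\fv_1]\ne0$.

Suppose now that $\fb_4^\perp$ consists of singular matrices. By Dieudonn\'e's theorem \cite{Die}, a space of singular $m\times m$ matrices has codimension at least $m$, and in case of equality its elements have a common left or right null vector. In that extreme case its orthogonal complement consists of matrices of rank at most one. As $\fb_4$ contains the identity, we get $s\ge m_3+1$.

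Hence $\Sigma\ge2m_3-c_1+d_3-d_1$. This exceeds $\Delta$ unless $\lambda=3^221^2$, $c_1=2$ and $d_3=d_1$, in which case it equals $\Delta$. If also $\Gamma=0$, then $\fb$ contains $\mathfrak y$ and hence $\fv_3$. This gives $d_1=0<d_3$, a contradiction.
\end{proof}

\begin{lem}\label{lem:fourtwo}
Inequality \eqref{eq:goal} holds for $\lambda=42^3$ and $\lambda=42^21^2$.
\end{lem}

\begin{proof}
Here $c_1=\dim\fb_1$, which is $0$ in the first case and at most $4$ in the second. Put $t=\dim\fb_4-1$ and $\epsilon=\dim\fb_3+2t$, so that $\Sigma=\epsilon-c_1$. Multiplication by $e$ gives $\dim\fb_2\le b+t+1$, and hence $\epsilon\ge6-b-c_1$.

Suppose $b=0$. For each $E^1_{ij}\in\fb$ the bracket with $E^1_{ji}$ is a non-zero element of $\mathfrak y$, so $E^1_{ji}\notin\fn_1$. Thus $\Gamma_1\ge c_1$ and $\Gamma+2\Sigma\ge12-3c_1$. This exceeds $2\Delta$ in both cases.

Suppose $b\ge1$. We claim that $\Gamma_2+\epsilon\ge3$. This is clear if $t\ge2$. Let $\fv$ be the space of maps of degree $2$ between the block of size $4$ and the blocks of size $2$, in both directions. The space $[\fv,\fb\cap\mathfrak y]$ has dimension at least $2$ and does not contain $e^2$. So if $t=1$, then $\Gamma_2\ge1$ and $\epsilon\ge2$.

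If $t=0$, then $\fv\cap\fn_2$ commutes with $\fb\cap\mathfrak y$. Its codimension in $\fv$ is therefore at least the sum of the dimensions of the row space and the column space of $\fb\cap\mathfrak y$. This gives $\Gamma_2\ge3$ if $b\ge2$. If $b=1$, it gives $\Gamma_2\ge2$, while $\epsilon\ge5-c_1\ge1$. The claim follows.

Consequently $\Gamma+2\Sigma\ge6-2c_1+\Gamma_1$. This exceeds $2\Delta$ unless $c_1=4$ and $\Gamma_1=0$. If $c_1=4$, then $b\le2$ because $\dim\fb=9$. For each $E^1_{ij}$, the space $[\fu_1,E^1_{ij}]$ is a full row or a full column of $\mathfrak y\simeq\Mat_2(L)$, and each row or column arises from only two of the $E^1_{ij}$. Hence $[\fu_1,\fb_1]\subset\mathfrak y$ has dimension at least $3>b$, and $\Gamma_1\ge1$.
\end{proof}

\begin{lem}\label{lem:staircase}
Inequality \eqref{eq:goal} holds for $\lambda=4321$.
\end{lem}

\begin{proof}
Index the blocks by their sizes. We need $\Gamma+2\Sigma\ge5$, so assume $\Sigma\le2$. The element $E^2_{22}$ commutes with neither $E^1_{23}$ nor $E^1_{32}$. So $c_3=1$ implies $E^2_{22}\notin\fb$ and $c_2\le1$. Now \eqref{eq:strings} gives $c_1=1$ and $\Sigma\ge1$.

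If $\Gamma=0$, then $\fb$ contains $E^2_{22}$, and hence $E^3_{23},E^3_{32},E^4_{24},E^4_{42}$. This would give $\Sigma=5$. So $\Gamma\ge1$, which settles the case $\Sigma=2$.

Let $\Sigma=1$. Then $c_1=c_2=c_3=1$, and the remaining strings have degrees $\{3\},\{3\}$ or $\{2,4\}$. In particular $\fb_5=0$. After transposing, we may assume that $E^1_{23}\in\fb$.

Since $E^2_{22}\notin\fb$, one of $E^1_{12},E^1_{21}$ lies outside $\fn_1$. So does $E^1_{32}$, because $[E^1_{23},E^1_{32}]=E^2_{22}-E^2_{33}$ does not commute with $E^1_{23}$. Finally, $\fb$ contains one of $E^2_{13},E^2_{31}$, and their bracket is $\pm E^4_{33}$. If $E^4_{33}\notin\fb$, then $\Gamma_2\ge1$. If $E^4_{33}\in\fb$, then $E^1_{34}\notin\fn_1$, as $[E^4_{33},E^1_{34}]=E^5_{34}\ne0$. In both cases $\Gamma\ge3$.
\end{proof}

Lemma~\ref{lem:radical}, the two tables, and Lemmas~\ref{lem:three}--\ref{lem:staircase} cover all Jordan types. This proves Theorem~\ref{thm:gradings}.

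\section{Class numbers and jets}\label{sec:end}

\subsection{Class numbers}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n\le10$ and suppose that $\int_\Lambda\tau\,dx=\infty$. Propositions~\ref{prop:integral} and~\ref{prop:patterson} give a non-zero measure $\mu$, concentrated on the $v$ with $\rad A_v\ne0$. For each such $v$, Theorem~\ref{thm:gradings} shows that $(A_v,x_{\mathrm{nil}})$ admits a contracting grading for almost every $x\in A_v$. By Theorem~\ref{thm:null} we get $\tilde\mu=0$, a contradiction.

So $\tau$ is integrable on $\Lambda$. The integrands in \eqref{eq:burnside} converge almost everywhere, and they lie between a positive constant and a constant multiple of $\tau$. Part (a) follows by dominated convergence.

For (b), combine \eqref{eq:burnside} with Proposition~\ref{prop:lower}. The exponent $\lfloor n^2/4\rfloor-3n+3$ vanishes for $n=11$, so the sum equals $\lfloor\ell/3\rfloor$. For $n\ge12$ the exponent is positive, and the term $m=\lfloor\ell/3\rfloor$ gives the stated bound. Lastly, $s_n(\ell)\ge k_n(\ell)$.
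\end{proof}

\subsection{Jets of the commuting scheme}
Let $\Com_n\subset\mathbb{A}^{2n^2}_{\mathbb{C}}$ be defined by the entries of $xy-yx$. It has dimension $n^2+n$ \cite{MT}, so its $m$th jet scheme $J_m$ has dimension at least $(m+1)(n^2+n)$.

We use two descriptions of its log canonical threshold. By Musta\c{t}\u{a} \cite{Mus},
\begin{equation}\label{eq:mustata}
\lct(\Com_n)=2n^2-\sup_{m\ge0}\frac{\dim J_m}{m+1}.
\end{equation}
By the theory of Igusa integrals \cite{VZ}, $\lct(\Com_n)$ is also the infimum, over all $p$-adic fields $F$, of
\[
\sup\Bigl\{s\Bigm|\int_{\Lambda\times\Lambda}\|xy-yx\|^{-s}\,dx\,dy<\infty\Bigr\}.
\]

\begin{cor}\label{cor:jets}
If $n\le10$, then $\lct(\Com_n)=n^2-n$ and $\dim J_m=(m+1)(n^2+n)$ for all $m$. If $n\ge12$, then
\[
\lct(\Com_n)\le n^2-1-\tfrac13\lfloor n^2/4\rfloor<n^2-n,
\]
and $\dim J_m>(m+1)(n^2+n)$ for some $m$.
\end{cor}

\begin{proof}
The pairs in $\Lambda\times\Lambda$ with $\|xy-yx\|\le q^{-\ell}$ have volume $q^{-(n^2-n)\ell}\int_\Lambda\tau_\ell\,dx$. For $n\le10$ this is $\asymp q^{-(n^2-n)\ell}$ for every $F$, since $\tau$ is integrable. For $n\ge12$ it is $\gg q^{-(n^2-1-\lfloor n^2/4\rfloor/3)\ell}$ by Proposition~\ref{prop:lower}. This gives the statements about the threshold, and \eqref{eq:mustata} gives those about jets.
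\end{proof}

\end{document}
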